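\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}[section]
\newtheorem{definition}{Definition}[section]

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\Hash}{Hash}
\DeclareMathOperator{\Walk}{Walk}
\DeclareMathOperator{\List}{List}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bc}[1]{\{0,1\}^{#1}}

\title{Recursive majority and simulation of randomized algorithms\\ without entropy loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An explicit optimal extractor would let us run any algorithm that needs $m$ random bits on any source of min-entropy $m$, with polynomial overhead. No such extractor is known. We prove that the simulation is nevertheless possible. In particular, two-sided error can be reduced from $1/3$ to $\delta$ with $m+\log(1/\delta)$ random bits and $\poly(\log(1/\delta))$ runs. Previously this amount of randomness required either one-sided error or superpolynomially many runs.

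More generally, we construct an explicit sampler that estimates the mean of any function $f\colon\bc m\to[0,1]$ to within $\eps$, with failure probability $\delta$, using $m+\log(1/\delta)$ random bits and $\poly(\log(1/\delta)/\eps)$ queries. The number of random bits is optimal up to an additive term logarithmic in the number of queries.

The majority vote over the seeds of an extractor is replaced by a recursive majority over a tree of logarithmic depth. We do not obtain an optimal extractor, and that problem remains open.
\end{abstract}

\section{Introduction}

\subsection{Extractors and the simulation problem}

A distribution has \emph{min-entropy} at least $k$ if no string has probability above $2^{-k}$. A function $\Ext\colon\bc n\times\bc d\to\bc m$ is a $(k,\eps)$-\emph{extractor} if its output is $\eps$-close to uniform whenever the first argument has min-entropy at least $k$ and the second, the \emph{seed}, is uniform and independent of the first.

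The classical use of an extractor is to run a randomized algorithm on an imperfect random string $x$. One runs the algorithm with random bits $\Ext(x,y)$ for every seed $y$ and takes the majority answer. For constant $\eps$ there exist extractors with $d=\log n+O(1)$ and $m\ge k$ \cite{RT}. If they were computable in polynomial time, a bit of min-entropy would be worth as much as a perfect random bit.

Musatov \cite{Mus} motivates extractors by this simulation, applies them to Muchnik's theorem on conditional codes, and singles out an explicit optimal extractor as the main open problem of the area. The application to Muchnik's theorem has since been obtained from dispersers, the one-sided relatives of extractors \cite{Teu,Zim}. The dispersers of Ta-Shma, Umans and Zuckerman \cite{TUZ} also give a simulation without entropy loss when the error is one-sided.

For two-sided error, the best simulations known to us come from extractors. With seed length $O(\log n)$ one can extract any constant fraction of the entropy \cite{LRVW,GUV}, and even all but $k/\log^c n$ bits for any fixed $c$ \cite{DKSS,TU}. The known way to extract everything takes seed length $O(\log^2 n)$ \cite{GUV}, so the simulation takes quasipolynomial time. See \cite{CW26} for a recent account. We remove both the entropy loss and the quasipolynomial overhead.

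\begin{theorem}\label{simulation}
Let $\mathcal A$ be a decision algorithm that uses $m$ random bits and errs with probability at most $1/3$. Let $n\ge m$ and $j\ge1$ be integers. There is a deterministic procedure that takes an input of $\mathcal A$ and a string $x\in\bc n$, and has the following properties.
\begin{itemize}
\item It runs $\mathcal A$ at most $2^j\poly(n-m+j)$ times and spends additional time $2^j\poly(n+j)$.
\item On every input, it gives a wrong answer for at most $2^{m-j}$ strings $x$.
\end{itemize}
Hence it errs with probability at most $2^{-j}$ when $x$ comes from any source of min-entropy at least $m$.
\end{theorem}

\subsection{Samplers and error reduction}

\begin{definition}
An $(\eps,\delta)$-\emph{sampler} on $\bc m$ uses $r$ uniform random bits to choose $t$ points of $\bc m$, queries a function $f\colon\bc m\to[0,1]$ at these points, and outputs a number. For every $f$, the output must be within $\eps$ of the mean of $f$ with probability at least $1-\delta$.
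\end{definition}

Theorem~\ref{simulation} is a consequence of the following result. Logarithms are binary.

\begin{theorem}\label{sampler}
For all $m\ge1$ and $\eps,\delta,\alpha\in(0,1/2]$ there are $(\eps,\delta)$-samplers on $\bc m$ with
\begin{itemize}
\item[(a)] $r\le m+\log(1/\delta)$ and $t=\poly(\log(1/\delta)/\eps)$;
\item[(b)] $r\le m+(1+\alpha)\log(1/\delta)+O(\log(1/\eps))$ and $t\le\alpha^{-O(1)}\eps^{-2}\log(1/\delta)$.
\end{itemize}
They run in time polynomial in $m$, $1/\eps$, $\log(1/\delta)$ and, in case (b), $1/\alpha$. All implicit constants are absolute.
\end{theorem}

Apart from degenerate cases, every sampler has $r\ge m+\log(1/\delta)-\log t-O(1)$ and $t=\Omega(\eps^{-2}\log(1/\delta))$ \cite{CEG}. So the randomness in (a) is optimal up to an additive $O(\log t)$, and the number of queries in (b) is optimal up to a constant factor for every fixed $\alpha$.

The table compares explicit samplers for constant $\eps$. Here $\Delta=\log(1/\delta)$ and $n=m+\Delta$.

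\begin{center}
\begin{tabular}{lll}
\hline
Construction & Random bits & Queries\\
\hline
Expander walks \cite{CoW,IZ,BGG} & $m+O(\Delta)$ & $O(\Delta)$\\
\cite{Z97,RVW,GUV}, fixed $\alpha$ & $m+(1+\alpha)\Delta$ & $\Delta^{O_\alpha(1)}$\\
\cite{DKSS,TU}, fixed $c$ & $m+\Delta+O(m/\log^c n)$ & $n^{O_c(1)}$\\
\cite{GUV} & $m+\Delta$ & $n^{O(\log n)}$\\
Theorem~\ref{sampler}(a) & $m+\Delta$ & $\poly(\Delta)$\\
Theorem~\ref{sampler}(b), any $\alpha$ & $m+(1+\alpha)\Delta+O(1)$ & $\alpha^{-O(1)}\Delta$\\
\hline
\end{tabular}
\end{center}

Samplers that output the average of the queried values are essentially the same as extractors \cite{Z97}. Ours output a recursive median of averages.

\begin{proof}[Idea of the proof]
We keep a \emph{core}, which is a string of almost full entropy, and a sequence of \emph{buffers} of geometrically increasing lengths. The buffers hold the $R$ bits of entropy that have not yet entered the core. One step does three things.
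\begin{enumerate}
\item It condenses the shortest buffer and appends the result to the core.
\item It shortens the core by an expander walk. This nearly halves the entropy deficiency of the core, and the removed bits go to the buffers.
\item It hashes each buffer into the next shorter one.
\end{enumerate}
The step reduces $R$ by a constant factor and uses a seed of constant length. With such a seed, our hashing misses a constant fraction of the entropy. But the missed entropy remains in the longer buffers, and later steps bring it forward faster than $R$ decreases. This resembles the treatment of misplaced elements in the sorting network of Ajtai, Koml\'os and Szemer\'edi \cite{AKS}.

The seed sequences form a tree of polynomial size. At each node a small constant fraction of the seeds may fail, so a vote over all leaves need not work. A separate vote at each node does work.
\end{proof}

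Several ingredients come from earlier work. Condensers with constant seed length are due to Barak, Kindler, Shaltiel, Sudakov and Wigderson \cite{BKSSW} and to Raz \cite{Raz}; ours is a variant of Zuckerman's point--line condenser \cite{Z07}. Saving unused entropy in a buffer comes from the zig-zag constructions \cite{RVW,CRVW}. Extracting repeatedly from what remains comes from Wigderson and Zuckerman \cite{WZ}.

\subsection{Organization of the paper}

Section~\ref{prelim} contains definitions, the main technical theorem and the known results that we use. Section~\ref{blocks} builds three families of maps with constant seed length. Section~\ref{tree} assembles them into a tree. Section~\ref{apps} derives Theorems~\ref{simulation} and~\ref{sampler}, gives a consequence for Kolmogorov complexity, and lists open questions.

\section{Basic definitions and known results}\label{prelim}

\subsection{Fibres and entropy}

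We write $[D]=\{1,\dots,D\}$, and $H$ for Shannon entropy. The \emph{density} of $T\subseteq\bc m$ is $|T|/2^m$.

\begin{definition}
Let $\varphi$ be a function on a finite nonempty set $S$. The \emph{fibre} of $x\in S$ is the set $\{x'\in S:\varphi(x')=\varphi(x)\}$. The \emph{loss} of $\varphi$ on $S$ is $\loss_S(\varphi)=H(X\mid\varphi(X))$, where $X$ is uniform on $S$.
\end{definition}

The loss is the average over $x\in S$ of the logarithm of the size of the fibre of $x$. Passing to a subset can only shrink fibres. Therefore
\begin{equation}\label{subset}
\loss_{S'}(\varphi)\le\frac{|S|}{|S'|}\,\loss_S(\varphi)\qquad\text{for nonempty }S'\subseteq S.
\end{equation}

\subsection{Trees of maps}

\begin{definition}
A \emph{tree of maps} of arity $D$ and depth $h$ assigns a map $F_\pi\colon\bc n\to\bc m$ to every leaf $\pi\in[D]^h$ of the complete $D$-ary tree. Fix $\beta>0$ and a set $T\subseteq\bc m$. A string $x$ is \emph{captured} by $T$ at a leaf $\pi$ if $F_\pi(x)\in T$. It is captured at an internal node if it is captured at $\beta D$ or more of the children of that node.
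\end{definition}

For $\beta=1/2$, think of $T$ as the set of random strings on which an algorithm errs. The recursive majority of its answers can then be wrong only if $x$ is captured at the root.

\begin{theorem}\label{main}
Fix a rational $\beta\in(0,1/2]$. For all integers $\Delta\ge1$ and $\rho\ge2$ there is an integer $\sigma=O(\Delta/\rho+\log\rho)$ such that the following holds for every $m\ge1$ and $n=m+\sigma+\Delta$.

There is a tree of maps $F_\pi\colon\bc n\to\bc m$, of arity $O(1)$ and depth $O(\log\rho)$, in which every set of density at most $2^{-\sigma}$ captures at the root less than a $2^{-\Delta}$ fraction of $\bc n$.

The number $\sigma$ and the values $F_\pi(x)$ are computable in time $\poly(n,\rho)$. The implicit constants depend only on $\beta$.
\end{theorem}

\subsection{Known results}

We use three external results. The first is the incidence theorem of Bourgain, Katz and Tao \cite{BKT}, for all set sizes and for the fields $\F_{2^p}$, in the form given in \cite{Z07}. We state it together with Vinh's bound for large sets \cite{Vinh}.

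\begin{theorem}[\cite{BKT,Z07,Vinh}]\label{incidence}
There is an absolute constant $\omega_0>0$ with the following property. Let $q=2^p$ with $p$ prime, and let $I$ be the number of incidences between at most $M$ points and at most $M$ lines in $\F_q^2$. If $M\le q^{1.9}$, then $I=O(M^{3/2-\omega_0})$. For every $M$ we have $I\le M^2/q+q^{1/2}M$.
\end{theorem}

For $q^{1.9}<M\le q^{2-2\tau}$ the second bound gives $I\le2M^2/q\le2M^{3/2-\tau/2}$. So for every $\tau>0$ there is $\omega\in(0,1/2)$ such that
\begin{equation}\label{inc}
I=O(M^{3/2-\omega})\qquad\text{whenever }M\le q^{2-2\tau}.
\end{equation}

\begin{theorem}[Margulis, Gabber and Galil; see {\cite[Section 8]{HLW}}]\label{expander}
For every $N$ there is an $8$-regular undirected graph on $\mathbb Z_N^2$, given by eight explicit affine permutations, whose normalized nontrivial eigenvalues have absolute value at most $5\sqrt2/8$.
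\end{theorem}

\begin{theorem}[\cite{BGG}; see also \cite{Gol}]\label{bgg}
For $\eps,\delta\in(0,1/2]$ there is an $(\eps,\delta)$-sampler on $\bc m$ with $O(\eps^{-2}\log(1/\delta))$ queries and $m+O(\log(1/\eps)+\log(1/\delta))$ random bits. It runs in time $\poly(m,1/\eps,\log(1/\delta))$.
\end{theorem}

\section{Maps with constant seed length}\label{blocks}

All maps in this section are computable in polynomial time. Recall that the field $\F_{2^p}$ can be constructed deterministically in time $\poly(p)$.

\subsection{The basic construction}

Let $q=2^p$ with $p$ prime. For $y\in\F_q$ define $B_y\colon\F_q^3\to\F_q^2$ by
\[
B_y(x_1,x_2,x_3)=(x_2+yx_1,\ x_3+yx_1x_2).
\]

\begin{lemma}\label{basic}
Let $\tau$ and $\omega$ be as in \eqref{inc}. Let $y\ne y'$, and let $T\subseteq\F_q^2$ have size at most $q^{2-2\tau}$. Then the number of $x$ with $B_y(x)\in T$ and $B_{y'}(x)\in T$ is $O(|T|^{3/2-\omega})$.
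\end{lemma}

\begin{proof}
Write $B_y(x)=(u,v)$ and $B_{y'}(x)=(u',v')$. In characteristic two,
\[
x_1=\frac{u+u'}{y+y'},\qquad x_2=\frac{y'u+yu'}{y+y'},\qquad x_3=v+yx_1x_2.
\]
So the two outputs determine $x$. Moreover,
\[
v+v'=(y+y')x_1x_2=uu'+\frac{y'u^2+yu'^2}{y+y'}.
\]
This says that the point $\bigl(u,\,v+y'u^2/(y+y')\bigr)$ lies on the line with slope $u'$ and intercept $v'+yu'^2/(y+y')$. The point is an injective function of $(u,v)$, and the line is an injective function of $(u',v')$. Thus the strings $x$ in question give distinct incidences between $|T|$ points and $|T|$ lines. Now apply \eqref{inc}.
\end{proof}

\subsection{A condenser for all entropies}

\begin{lemma}\label{condenser}
For every $\tau\in(0,1/4]$ there are a rational $\gamma\in(0,\tau]$ and integers $C,D$ with the following property. For all sufficiently large $n$ there are $\ell\in[\gamma n,2\gamma n]$ and maps $\Con_y\colon\bc n\to\bc\ell$, $y\in[D]$, such that for every $T\subseteq\bc\ell$ with $|T|\le2^{(1-\tau)\ell}$ the set
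\[
\List(T)=\{z:\Pr\nolimits_y[\Con_y(z)\in T]>\tau\}
\]
has at most $C|T|^{\tau/\gamma}$ elements.
\end{lemma}

\begin{proof}
Take $\omega$ from \eqref{inc}. Choose an integer $d$ with $(1-2\omega/3)^d\le\tau$ and put $\gamma=(2/3)^d$. Then $\gamma\le\tau$ and $(3/2-\omega)^d\le\tau/\gamma$. Let $D_0=\lceil d/\tau\rceil$.

Put $n_0=n$ and $n_{i+1}=2p_i$, where $p_i$ is the least prime not below $n_i/3$. By the prime number theorem, $n_{i+1}=(2/3+o(1))n_i$. So $\ell=n_d$ lies in $[\gamma n,2\gamma n]$ for large $n$.

Stage $i$, for $0\le i<d$, pads an $n_i$-bit string with zeros to length $3p_i$. It then applies $B_y$, where $y$ is one of $D_0$ fixed distinct elements of $\F_{2^{p_i}}$. The map $\Con$ is the composition of the $d$ stages with independent seeds, so $D=D_0^d$.

Put $T_d=T$. For $i<d$, let $T_i$ consist of the $n_i$-bit strings that stage $i$ sends into $T_{i+1}$ for at least two seeds. If $|T_{i+1}|\le2^{(1-\tau)n_{i+1}}$, then Lemma~\ref{basic}, summed over pairs of seeds, gives
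\[
|T_i|=O(|T_{i+1}|^{3/2-\omega}).
\]
For large $n$ this is at most $2^{(1-\tau)n_i}$, because $(3/2-\omega)n_{i+1}=(1-2\omega/3+o(1))n_i$. By downward induction the displayed bound holds for every $i$. Hence $|T_0|\le C|T|^{\tau/\gamma}$ for a constant $C$.

A string outside $T_i$ enters $T_{i+1}$ with probability at most $1/D_0$. So a string outside $T_0$ ends in $T$ with probability at most $d/D_0\le\tau$. Therefore $\List(T)\subseteq T_0$.
\end{proof}

\subsection{Hashing with small relative loss}

The next bound has no additive error term. This matters because Section~\ref{tree} multiplies all losses by a constant at every level.

\begin{lemma}\label{hash}
For every $\eta\in(0,1)$ there are $\theta>0$ and an integer $D$ with the following property. For all sufficiently large $n$ there are maps $\Hash_y\colon\bc n\to\bc{\lfloor n/16\rfloor}$, $y\in[D]$, such that
\[
\E_y\,H(Z\mid\Hash_y(Z))\le\eta\log M
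\]
for every random variable $Z$ on $\bc n$ that takes at most $M\le2^{\theta n}$ values.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{condenser} with $\tau$ so small that $(8\ln(2/\eta)+2)\tau\le1/32$. Put $\theta=\gamma/2$ and $\kappa=\tau/\gamma\ge1$. In this proof the constants in $O(\cdot)$ depend only on $\eta$.

\emph{One application of the condenser.} Let $Y$ be a uniform seed independent of $Z$, and let $V=\Con_Y(Z)$. For an integer $s\ge0$ put
\[
T_s=\{v:\Pr[V=v]\ge2^{-s}\}.
\]
Then $|T_s|\le2^s$. Also $|T_s|\le2^{(1-\tau)\ell}$ for large $n$, since $V$ takes $O(2^{\ell/2})$ values.

For $z$ in the support of $Z$, let $s(z)$ be the least $s$ such that $\Con_y(z)\in T_s$ for more than half of the seeds. Write $\bar s=\E\,s(Z)$. By Lemma~\ref{condenser}, at most $C2^{\kappa s}$ strings have $s(z)=s$. Unary coding gives $H(s(Z))\le\bar s+1$. Hence
\[
H(Z)\le(\bar s+1)+(\kappa\bar s+\log C)\le2\kappa\bar s+O(1).
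\]
If $s(z)\ge1$, then at least half of the seeds send $z$ to a value of probability below $2^{-(s(z)-1)}$. Hence $H(V)\ge(\bar s-1)/2$. Since $H(V\mid Y)\ge H(V)-O(1)$, we obtain
\begin{equation}\label{once}
H(Z\mid V,Y)=H(Z)-H(V\mid Y)\le\Bigl(1-\frac1{4\kappa}\Bigr)H(Z)+O(1).
\end{equation}

\emph{Large supports.} The first part of $\Hash$ consists of $u=\lceil4\kappa\ln(2/\eta)\rceil$ outputs of $\Con$ on the same string, with independent seeds. Its length is
\[
u\ell\le(8\ln(2/\eta)+2)\tau n\le n/32.
\]
Conditioning on earlier seeds and outputs does not enlarge the support of $Z$, so \eqref{once} applies $u$ times. The average remaining entropy is at most $(\eta/2)\log M+O(1)$. This proves the required bound for $M\ge K$, where $K$ is a constant depending on $\eta$.

\emph{Small supports.} View $z$ as a polynomial of degree less than $64$ over the field of size $2^{\lceil n/64\rceil}$. The second part of $\Hash$ is the value of this polynomial at one of $\lceil64K^2/\eta\rceil$ fixed points, chosen by an independent part of the seed. Two distinct strings collide at no more than $63$ points. So if $M<K$, this part is injective on the support of $Z$ with probability at least $1-\eta$. When it is not injective, the remaining entropy is still at most $\log M$. The bound follows in this case too.

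For large $n$ the two parts fit into $\lfloor n/16\rfloor$ bits, and we pad them with zeros.
\end{proof}

\subsection{Expander walks}

\begin{lemma}\label{walk}
Let $L,D,e$ be positive integers with $L$ even, and let $b\ge18De$. There are maps $\Walk_y\colon\bc L\times\bc b\to\bc L$, $y\in[D]$, with two properties.
\begin{itemize}
\item[(a)] For all $y$ and $w$, the map $u\mapsto\Walk_y(u,w)$ is a permutation.
\item[(b)] If $y\ne y'$ and the sets $T,T'$ have density at most $\nu$, then
\[
\Pr\nolimits_{u,w}[\Walk_y(u,w)\in T\text{ and }\Walk_{y'}(u,w)\in T']\le\nu^2+2^{-e}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Use the graph of Theorem~\ref{expander} with $N=2^{L/2}$. Read the first $18De$ bits of $w$ as the labels of a walk of $6De$ steps starting at $u$. Let $\Walk_y(u,w)$ be the position after $6ye$ steps. Every step is a permutation, which gives (a). Any two of these positions are at least $6e$ steps apart, and $(5\sqrt2/8)^6<1/2$. So (b) follows from the expander mixing lemma.
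\end{proof}

\section{Construction of the tree}\label{tree}

\subsection{Constants and states}

Fix $\beta$ and choose constants in the following order.
\begin{enumerate}
\item Put $\mu=2^{15}/\beta^3$ and $\eta=\mu^{-2}$. Lemma~\ref{hash} gives $\theta$ and a number of seeds $D_3$.
\item Choose an integer $A\ge\max\{2,1/\theta\}$, and put $D_2=\lceil8/\beta\rceil$.
\item Put $\tau=\min\{\beta/8,\ 1/(16A),\ 1/(1000D_2)\}$. Lemma~\ref{condenser} gives $\gamma$, $C$ and a number of seeds $D_1$.
\item Put $g=\gamma A$, $\zeta=8\tau g$ and $D=D_1D_2D_3$. Note that $g\le1/16$ and $\zeta\le1$.
\item Let $R_{\min}$ be sufficiently large in terms of all these constants.
\end{enumerate}

Fix also an input length $n$ and an even integer $k$. For an even integer $R>0$ put
\[
L(R)=\max\{0,\,k-R\}.
\]

\begin{definition}
A \emph{state} of scale $R$ is a tuple of functions $(c;z_0,\dots,z_J)$ on $\bc n$. The \emph{core} $c$ has output length $L=L(R)$. The \emph{buffer} $z_j$ has output length $4^jAR$. A nonempty set $S\subseteq\bc n$ \emph{fits} the state if
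\begin{gather}
\text{every fibre of $c$ in $S$ has at most $2^{k-L+\zeta R}$ elements},\label{fitcore}\\
\sum_{j=0}^J\mu^j\loss_S(c,z_j)\le\frac{\beta R}{64}.\label{fitbuf}
\end{gather}
\end{definition}

For a set of about $2^k$ strings, \eqref{fitcore} says that the core lacks at most about $\zeta R$ bits of min-entropy. Condition \eqref{fitbuf} says that the information missing from the pair $(c,z_j)$ decreases geometrically with $j$.

\subsection{One step of the construction}

Let $R\ge R_{\min}$ and $J\ge1$. Put $R'=R-2\lfloor gR/4\rfloor$ and $L'=L(R')$. Then
\begin{equation}\label{scales}
\frac{3R}4\le R'\le\Bigl(1-\frac g4\Bigr)R,\qquad 0\le L'-L\le\frac{gR}2.
\end{equation}

\begin{algorithm}\label{step}
Given a state $(c;z_0,\dots,z_J)$ of scale $R$ and a seed $y=(y_1,y_2,y_3)\in[D_1]\times[D_2]\times[D_3]$, form the \emph{child} state $(c';z'_0,\dots,z'_{J-1})$ of scale $R'$ as follows.
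\begin{enumerate}
\item If $L'=0$, let $c'$ and $w$ be empty, and go to step 4.
\item Concatenate $c$ with $\Con_{y_1}(z_0)$. Split the result as $(u,w)$ with $|u|=L'$.
\item Put $c'=\Walk_{y_2}(u,w)$, using Lemma~\ref{walk} with $D_2$ seeds and $e=\lceil2\zeta R\rceil$.
\item For $0\le j<J$ put
\[
z'_j=\bigl(w,\ z_{j-1},\ \Hash_{y_3}(z_{j+1})\bigr),
\]
padded with zeros to length $4^jAR'$. Here $z_{-1}$ is empty.
\end{enumerate}
\end{algorithm}

We check that the lengths are admissible. The length $\ell$ of $\Con_{y_1}(z_0)$ lies in $[gR,2gR]$. So in step 2 the length $|w|=L+\ell-L'$ lies in $[gR/2,2gR]$. Lemma~\ref{walk} applies because
\[
18D_2e\le54D_2\zeta R=432D_2\tau gR\le gR/2.
\]
Each of the three parts of $z'_j$ has length at most $4^jAR/4$. By \eqref{scales}, together they fit into $4^jAR'$ bits.

For a fixed seed, the pair $(c',w)$ determines $c$. If $L'>0$ this follows from Lemma~\ref{walk}(a). If $L'=0$, then $c$ is empty.

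\subsection{Analysis of one step}

\begin{lemma}\label{descent}
Let $S$ fit a state of scale $R\ge R_{\min}$ with $J\ge1$, and suppose that
\[
2^{k-\zeta R/8}\le|S|\le2^k.
\]
Let subsets $S_y\subseteq S$ be given, one for each seed, such that every $x\in S$ lies in at least $\beta D$ of them. Then there are a seed $y$ and a set $S'\subseteq S_y$ such that $|S'|\ge(\beta/8)|S|$ and $S'$ fits the child state with seed $y$.
\end{lemma}

\begin{proof}
Let $X$ be uniform on $S$, and let $Y=(Y_1,Y_2,Y_3)$ be an independent uniform seed. Call a pair $(x,y)$ \emph{overloaded} if, for the child with seed $y$, the fibre of $x$ under $c'$ in $S$ has more than $2^{k-L'+\zeta R'}$ elements. For the same child put
\[
\Psi_y=\sum_{j=0}^{J-1}\mu^j\loss_S(c',z'_j).
\]
The lemma follows from two claims, proved below.

\begin{claim}\label{coreclaim}
The pair $(X,Y)$ is overloaded with probability at most $5\beta/8$.
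\end{claim}

\begin{claim}\label{bufclaim}
$\E\,\Psi_Y\le4R/\mu$.
\end{claim}

Let $S'_y$ consist of those $x\in S_y$ for which $(x,y)$ is not overloaded. By Claim~\ref{coreclaim}, the average of $|S'_y|/|S|$ is at least $3\beta/8$. So $|S'_y|\ge(\beta/8)|S|$ for at least a $\beta/4$ fraction of the seeds. By Claim~\ref{bufclaim} and Markov's inequality, $\Psi_y\le32R/(\beta\mu)$ for all but a $\beta/8$ fraction of the seeds.

Choose $y$ with both properties and put $S'=S'_y$. Condition \eqref{fitcore} holds for the child because we removed the overloaded pairs. By \eqref{subset}, the left side of \eqref{fitbuf} for $S'$ and the child is at most
\[
\frac8\beta\cdot\frac{32R}{\beta\mu}=\frac{\beta R}{128}\le\frac{\beta R'}{64}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{coreclaim}]
If $L'=0$, no pair is overloaded, since $|S|\le2^k$. So assume $L'>0$. Then $k-L\ge k-L'=R'\ge3R/4$. Put
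\[
Q=D_1\,2^{k-L+\zeta R-(1-\tau)\ell}.
\]
For $v\in\bc L$, let $T_v$ be the set of those $a\in\bc\ell$ for which there is a seed $y_1$ with
\[
\bigl|\{x\in S: c(x)=v,\ \Con_{y_1}(z_0(x))=a\}\bigr|>Q.
\]
By \eqref{fitcore}, each $y_1$ contributes at most $2^{(1-\tau)\ell}/D_1$ strings to $T_v$. So Lemma~\ref{condenser} applies to $T_v$ and gives
\begin{equation}\label{listbound}
|\List(T_v)|\le C2^{\ell\tau/\gamma}\le C2^{2\tau AR}\le C2^{R/8}.
\end{equation}

Write $T=T_{c(X)}$ and $Z=z_0(X)$. Whether a pair is overloaded does not depend on $y_3$. Let $N$ be the number of $y_2\in[D_2]$ for which $X$ is overloaded with the seeds $Y_1$ and $y_2$. If $(X,Y)$ is overloaded, one of the following five events occurs. We show that each has probability at most $\beta/8$.

\emph{Event 1: the fibre of $X$ under $(c,z_0)$ has more than $2^{R/8}$ elements.} By \eqref{fitbuf}, the expected logarithm of the size of this fibre is at most $\beta R/64$. Markov's inequality gives the bound.

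\emph{Event 2: that fibre has at most $2^{R/8}$ elements, and $Z\in\List(T)$.} By \eqref{listbound}, the number of such $x$ is at most
\[
2^L\cdot C2^{R/8}\cdot2^{R/8}\le C2^{k-R/2}.
\]
The probability is therefore at most $C2^{-3R/8}\le\beta/8$.

\emph{Event 3: $Z\notin\List(T)$, but $\Con_{Y_1}(Z)\in T$.} The set $T$ does not depend on $Y_1$. By the definition of $\List$, the probability is at most $\tau\le\beta/8$.

\emph{Event 4: $\Con_{Y_1}(Z)\notin T$ and $N\ge2$.} Fix $y_1$. For each $y_2$, call a value of $c'$ \emph{heavy} if more than $2^{k-L'+\zeta R'}$ elements of $S$ have that value. Since $|S|\le2^k$, the heavy values have density at most $2^{-\zeta R'}$. By Lemma~\ref{walk}(b), the fraction of strings $(u,w)\in\bc{L+\ell}$ that lead to heavy values for two different $y_2$ is at most
\[
\binom{D_2}2\bigl(2^{-2\zeta R'}+2^{-e}\bigr)\le D_2^2\,2^{-2\zeta R'}.
\]
Each such string arises in step 2 of Algorithm~\ref{step} from at most $Q$ of the elements $x$ in this event, because $\Con_{y_1}(z_0(x))\notin T_{c(x)}$. So the number of these elements is at most
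\[
2^{L+\ell}\cdot D_2^2\,2^{-2\zeta R'}\cdot Q
=D_1D_2^2\,2^{k+\zeta R+\tau\ell-2\zeta R'}
\le D_1D_2^2\,2^{k-\zeta R/4}.
\]
Here we used $\tau\ell\le2\tau gR=\zeta R/4$ and $R'\ge3R/4$. The probability is at most $D_1D_2^2\,2^{-\zeta R/8}\le\beta/8$.

\emph{Event 5: $N=1$, and $Y_2$ is the one seed counted by $N$.} The probability is at most $1/D_2\le\beta/8$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{bufclaim}]
For $-1\le j\le J$ put $\lambda_j=\loss_S(c,z_j)$. By \eqref{fitcore} and $k-L\le R$, every fibre of $c$ has at most $2^{2R}$ elements. In particular $\lambda_{-1}\le2R$.

Fix $0\le j<J$, and put $W=(c(X),z_{j-1}(X))$ and $Z=z_{j+1}(X)$. For a fixed seed, the pair $(c',z'_j)$ determines $w$, hence $c$, and hence both $W$ and $\Hash_{y_3}(Z)$. Therefore
\begin{align*}
\loss_S(c',z'_j)&\le H\bigl(X\mid W,\Hash_{y_3}(Z)\bigr)\\
&=H(X\mid W,Z)+H\bigl(Z\mid W,\Hash_{y_3}(Z)\bigr).
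\end{align*}
The first term is at most $\lambda_{j+1}$.

For the second term, fix a value of $W$ and let $M$ be the size of its fibre in $S$. On this fibre $Z$ takes at most $M$ values, and $M\le2^{2R}\le2^{\theta\cdot4^{j+1}AR}$. By Lemma~\ref{hash}, the remaining entropy of $Z$, averaged over $y_3$, is at most $\eta\log M$. The average of $\log M$ over $W$ is $\lambda_{j-1}$. So
\[
\E_y\loss_S(c',z'_j)\le\lambda_{j+1}+\eta\lambda_{j-1}.
\]
Put $\Phi=\sum_{j=0}^J\mu^j\lambda_j$, which is at most $R$ by \eqref{fitbuf}. Summing with weights $\mu^j$ and using $\eta=\mu^{-2}$, we get
\[
\E\,\Psi_Y\le\frac\Phi\mu+\eta\mu\Phi+\eta\lambda_{-1}\le\frac{2R}\mu+\frac{2R}{\mu^2}\le\frac{4R}\mu.\qedhere
\]
\end{proof}

\subsection{The final tree}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Parameters.} Let $R_0$ be the least even integer not below $(\Delta+1)/\zeta$. Then $R_0\le4\Delta/\zeta$. Put
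\[
h_0=\Bigl\lceil\frac4g\Bigr\rceil\Bigl\lceil\log\frac{4\rho}\zeta\Bigr\rceil,\qquad
R_*=\max\Bigl\{R_{\min},\ \frac\Delta\rho,\ \frac{8h_0}\zeta\Bigl\lceil\log\frac8\beta\Bigr\rceil\Bigr\},\qquad
\sigma=\lceil2R_*\rceil+1.
\]
Thus $h_0=O(\log\rho)$ and $\sigma=O(\Delta/\rho+\log\rho)$.

Define $R_{i+1}=R_i-2\lfloor gR_i/4\rfloor$, and let $h$ be the first index with $R_h\le R_*$. Since $(1-g/4)^{h_0}R_0\le\Delta/\rho$, inequality \eqref{scales} gives $h\le h_0$.

Let $k$ be the largest even integer not above $m+\sigma$. Then
\[
\Delta\le n-k\le\Delta+1\le\zeta R_0,\qquad L(R_h)\ge k-R_*\ge m.
\]

\emph{The maps.} The root carries a state of scale $R_0$ with $J=h$. Its core is the prefix of $x$ of length $L(R_0)$. Each of its buffers is the rest of $x$, padded with zeros. There is room for this, because
\[
n-L(R_0)\le\zeta R_0+R_0\le AR_0.
\]
Algorithm~\ref{step} assigns a state of scale $R_i$ to every node of depth $i\le h$. At a leaf $\pi$, let $F_\pi(x)$ be the first $m$ bits of the core. Every buffer has length at most $4^hAR_0=\rho^{O(1)}\Delta$, so $F_\pi(x)$ is computable in time $\poly(n,\rho)$.

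\emph{Counting captured strings.} Let $T$ have density at most $2^{-\sigma}$. Suppose that it captures at least $2^k$ strings at the root, and let $S_0$ consist of exactly $2^k$ of them. The set $S_0$ fits the root state. Indeed, the fibres of the core have at most $2^{n-L(R_0)}\le2^{k-L(R_0)+\zeta R_0}$ elements, and all losses in \eqref{fitbuf} are zero.

We find a path from the root to a leaf and sets $S_0\supseteq S_1\supseteq\dots\supseteq S_h$ with three properties:
\begin{itemize}
\item $S_i$ fits the state at the node of depth $i$ on the path;
\item every string of $S_i$ is captured at that node;
\item $|S_i|\ge(\beta/8)^i\,2^k$.
\end{itemize}
By the choice of $R_*$, the last property implies $|S_i|\ge2^{k-\zeta R_*/8}$. For $i<h$ we have $R_i>R_*$, so Lemma~\ref{descent} applies to $S_i$. As the subset for a seed $y$, take the strings of $S_i$ captured at the child $y$. The lemma supplies the next node and the next set.

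Let $\pi$ be the leaf reached, and let $L=L(R_h)$. Every $x\in S_h$ has $F_\pi(x)\in T$. So the core takes at most $2^{L-\sigma}$ values on $S_h$. By \eqref{fitcore}, each value is taken at most $2^{k-L+R_*}$ times. Therefore
\[
2^{k-R_*}\le|S_h|\le2^{k+R_*-\sigma},
\]
which contradicts $\sigma>2R_*$. Hence fewer than $2^k\le2^{n-\Delta}$ strings are captured at the root.
\end{proof}

\section{Sampling and simulation}\label{apps}

\subsection{Construction of the sampler}

We use a standard exchange of random bits for queries. Given $f$ on $\bc m$ and $j<m$, average $f$ over its last $j$ bits. The resulting function on $\bc{m-j}$ has the same mean, and each of its values costs $2^j$ queries to $f$. If $j\ge m$, then $2^j$ queries give the exact mean with no random bits.

\begin{proof}[Proof of Theorem~\ref{sampler}]
Let $\Delta=\lceil\log(1/\delta)\rceil$ and $\rho\ge2$. Take $\sigma$ from Theorem~\ref{main} with $\beta=1/2$. Recall that $\sigma$ does not depend on the output length.

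Theorem~\ref{bgg} gives an $(\eps,2^{-\sigma})$-sampler on $\bc m$ with $O(\sigma/\eps^2)$ queries and
\[
m'=m+O(\sigma+\log(1/\eps))
\]
random bits. Take the tree of Theorem~\ref{main} with output length $m'$.

The new sampler chooses a uniform string $x$ of length $m'+\sigma+\Delta$. It labels each leaf $\pi$ with the estimate that the old sampler produces from the random bits $F_\pi(x)$. It labels each internal node with the median of the labels of its children, meaning the $\lceil D/2\rceil$-th smallest. It outputs the label of the root.

Fix $f$, and let $T\subseteq\bc{m'}$ be the set of random strings on which the old sampler errs by more than $\eps$. This set has density at most $2^{-\sigma}$. If a median lies outside an interval, then so do at least half of the numbers. By induction from the leaves, a label can err by more than $\eps$ only if $x$ is captured by $T$ at that node. So the new sampler fails with probability less than $2^{-\Delta}\le\delta$.

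The tree has $\rho^{O(1)}$ leaves. Hence
\[
r\le m+\log(1/\delta)+O\bigl(\Delta/\rho+\log\rho+\log(1/\eps)\bigr),\qquad t\le\rho^{O(1)}\Delta/\eps^2.
\]

For (a), take $\rho=\Delta+1$. The $O(\cdot)$ term becomes $O(\log(\rho/\eps))$. Remove it by the exchange described above, which multiplies $t$ by $\poly(\rho/\eps)$.

For (b), take $\rho=\lceil C'/\alpha\rceil$ with a sufficiently large constant $C'$. The term $O(\Delta/\rho)$ is then at most $\alpha\log(1/\delta)$. Remove the term $O(\log\rho)$ by the exchange, which multiplies $t$ by $\alpha^{-O(1)}$.
\end{proof}

\subsection{Weak sources and strings of high complexity}

\begin{proof}[Proof of Theorem~\ref{simulation}]
Fix an input, and let $f\colon\bc m\to\{0,1\}$ indicate the random strings on which $\mathcal A$ accepts. The mean of $f$ is at most $1/3$ or at least $2/3$.

If $j\ge m$, compute the mean exactly. Otherwise, average $f$ over its last $j$ bits. Apply Theorem~\ref{sampler}(a) on $\bc{m-j}$ with $\eps=1/8$ and $\delta=2^{m-j-n}$. This sampler needs at most $m-j+\log(1/\delta)=n$ random bits, which we take from $x$. Accept if the estimate exceeds $1/2$.

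The answer is wrong for at most $\delta2^n=2^{m-j}$ strings $x$, and the number of runs is $2^j\poly(n-m+j)$. A source of min-entropy at least $m$ gives these strings total probability at most $2^{-j}$.
\end{proof}

The theorem also has a form for individual strings. Let $KS$ denote plain Kolmogorov complexity. Given an input $v$ and the numbers $n$ and $j$, the list of strings $x$ that lead to a wrong answer is computable. So each of them satisfies
\[
KS(x\mid v,n)\le m-j+2\log j+O(1).
\]
Take $j$ to be a sufficiently large constant, depending on $\mathcal A$. The procedure is then correct for \emph{every} $x\in\bc n$ with $KS(x\mid v,n)\ge m$, and its overhead is polynomial in $n$.

\subsection{Open questions}

Theorem~\ref{main} does not give an optimal extractor. If $x$ is not captured at the root, the definition guarantees only that a $(1-\beta)^h$ fraction of the leaves send $x$ outside $T$. This suffices when all seeds can be tried. It does not suffice when a single random seed must work, as in privacy amplification. An explicit extractor with seed length $O(\log n)$ and entropy loss $O(\log n)$ remains unknown.

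The degree of the polynomial in Theorem~\ref{sampler}(a) is a large constant, which we have not tried to optimize. Can an explicit sampler use $m+\log(1/\delta)$ random bits and only $O(\log(1/\delta))$ queries for constant $\eps$?

\end{document}
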